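\documentclass[11pt]{article}
\usepackage{times,amssymb,amsmath,latexsym}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{corollary}{\sc Corollary}
\newtheorem{definition}{\sc Definition}
\newtheorem{observation}{\sc Observation}
\newenvironment{proof}{\noindent\emph{Proof}. }{\hfill$\Box$\medskip}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Finding maximum stable sets in graphs with few independent\\ long holes takes quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For graphs without $s$ disjoint and pairwise non-adjacent induced cycles of length at least $t$, the maximum weight stable set problem is known to have a quasi-polynomial approximation scheme. We show that it can be solved exactly in quasi-polynomial time for all fixed $s$ and $t$, and so can list 3-colouring. We also show that, already for $s=2$ and $t=5$, the stable set problem has no polynomial time algorithm unless FPT${}={}$W[1], and no $n^{o(\log n)}$ time algorithm unless the Exponential Time Hypothesis fails.
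\end{abstract}

\section{Introduction}

A \emph{stable set} in a graph is a set of pairwise non-adjacent vertices. Given a graph with weights on its vertices, the {\sc maximum weight stable set} problem (MWSS) asks for a stable set of largest total weight. The problem is NP-hard, and much effort has gone into finding the hereditary classes in which it becomes easier.

Several of these classes are defined by restricting induced cycles. Two sets of vertices are \emph{anticomplete} if they are disjoint and no edge joins them. Let $\G(s,t)$ be the class of graphs that do not have $s$ pairwise anticomplete induced cycles, each of length at least $t$. These are the graphs that exclude $sC_t$ as an induced minor. Thus $\G(1,4)$ is the class of chordal graphs, and $\G(1,t+1)$ contains all $P_t$-free graphs.

MWSS can be solved in polynomial time in $\G(1,5)$ \cite{ACPRT}. It can be solved in quasi-polynomial time in $P_t$-free graphs \cite{GL,PPR}, in $\G(1,t)$ \cite{GLPPR}, and in $\G(s,3)$ \cite{Bonamy}; the last result is extended in \cite{BDGTW,NR}. For general $s$ and $t$, Bonnet, Czy\.zewska, Masa\v{r}\'ik, Pilipczuk and Rz\k{a}\.zewski \cite{BCMPR} gave a quasi-polynomial approximation scheme (QPTAS), which leaves the complexity of the exact problem open. Much of this work is motivated by a question of Dallard, Milani\v{c} and \v{S}torgel \cite{DMS}: is MWSS polynomial whenever a planar graph $H$ is excluded as an induced minor? Bonnet and Chang have announced NP-hardness when $H$ is the $5\times5$ grid.\footnote{This announcement, and the one mentioned before Lemma~\ref{lem:hit}, are quoted from memory. No proof below depends on them.} That result concerns a much larger forbidden graph and does not decide the case $H=sC_t$. Table~\ref{tab} lists the best bounds known to us.

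\begin{table}[h]
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $t=3$ & $t=4$ & $t=5$ & $t\ge6$\\
\hline
$s=1$ & P & P & P & QP\\
$s\ge2$, previously & QP & QPTAS & QPTAS & QPTAS\\
$s\ge2$, this paper & QP & {\bf QP} & {\bf QP, not P} & {\bf QP, not P}\\
\hline
\end{tabular}
\caption{MWSS in $\G(s,t)$. QP stands for quasi-polynomial time; ``not P'' assumes FPT${}\ne{}$W[1].}
\label{tab}
\end{center}
\end{table}

We prove two results. First, MWSS and list 3-colouring can be solved in time $n^{O(\log^{15}n)}$ in every class $\G(s,t)$. Second, even without weights, MWSS has no polynomial time algorithm in $\G(2,5)$ unless FPT${}={}$W[1], and no $n^{o(\log n)}$ time algorithm under the Exponential Time Hypothesis (ETH). Hence, under ETH, the problem is neither polynomial nor NP-hard for every $s\ge2$ and $t\ge5$. In particular, the question of \cite{DMS} has a negative answer for $H=2C_5$, although it has a positive answer for $H=C_5$.

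The algorithm resembles in outline the method of Ho\`ang, Kami\'nski, Lozin, Sawada and Shu \cite{HKLSS} for colouring $P_5$-free graphs. They colour a small dominating set, and then branch to remove the dependencies between the neighbourhoods of its vertices. Branching is affordable because two unrelated dependencies, together with a dominating vertex, would form the forbidden subgraph. Our small sets dominate only a vertex of each long cycle, and our dependencies are paths of unbounded length. The reason for success is the same: the dominating vertices, even after they are coloured and deleted, close unrelated dependencies into forbidden cycles. We also use the potential function of Pilipczuk, Pilipczuk and Rz\k{a}\.zewski \cite{PPR}, and the idea of Gartland and Lokshtanov \cite{GL} of collecting many dominated separators with small overlap.

Section~\ref{sec:defs} gives the definitions and the domination lemmas. Section~\ref{sec:algo} presents the algorithm, and Section~\ref{sec:lower} the lower bound. Section~\ref{sec:summary} closes with some open problems.

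\section{Background and Definitions}\label{sec:defs}

Graphs are finite and simple. We write $G[A]$ for the subgraph induced by $A$, and $N[A]$ for $A$ together with its neighbours. Two sets \emph{touch} if they are not anticomplete. Since $\G(s,3)\subseteq\G(s,4)$, we fix $s\ge1$ and $t\ge4$. Constants in $O(\cdot)$ may depend on both. A \emph{long hole} is an induced cycle with at least $t$ vertices. We use two classical theorems.

\begin{theorem}[Erd\H{o}s and P\'osa \cite{EP}]\label{thm:ep}
For every $s$ there is $e(s)$ such that every graph without $s$ disjoint cycles can be made a forest by deleting at most $e(s)$ vertices.
\end{theorem}

\begin{theorem}[Gy\'arf\'as \cite{Gy}; see \cite{CPPT}]\label{thm:gy}
Every graph $G$ with non-negative vertex weights has an induced path $P$, possibly empty, such that each component of $G-N[P]$ has at most half of the total weight.
\end{theorem}

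\begin{observation}\label{obs}
Let $W$ be a path on $t$ vertices, all of degree two in a graph $F$. If $W$ lies on a cycle of $F$, then $F$ has a long hole.
\end{observation}

Indeed, a shortest cycle through $W$ has no chord.

The next two lemmas supply our dominating sets, and we claim no novelty for them. The first is proved by the ear method of Simonovits \cite{Sim}, as adapted to induced cycles in \cite{AGHK}. A version with a much better bound has been announced by Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, Reinald and Rz\k{a}\.zewski. The second follows \cite{CPPT,GLPPR}.

\begin{lemma}\label{lem:hit}
Every $G\in\G(s,t)$ has a set $X$ of $O(1)$ vertices such that $G-N[X]$ has no long hole.
\end{lemma}

\begin{proof}
We use induction on $s$, and may assume that $G$ has a long hole. Put $d=t+3$. We grow a connected induced subgraph $H$ and a non-empty set $Y\subseteq V(H)$ with the following properties. All distances are measured in $H$.
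\begin{enumerate}
\item[(a)] $Y$ contains every vertex within distance $d$ of a vertex whose degree in $H$ is not two.
\item[(b)] If $v\notin N[Y]\cup V(H)$, then any two neighbours of $v$ in $H$ are at distance at most two.
\end{enumerate}
At first $H$ is a shortest long hole and $Y$ consists of $t$ consecutive vertices of it. If $v$ violated (b), then its first and last neighbours on the path $H-Y$ would give a shorter long hole through $v$ and $Y$.

\emph{Adding ears.} An \emph{ear} is a path $r_1\ldots r_k$, $k\ge2$, that avoids $N[Y]\cup V(H)$, in which exactly $r_1$ and $r_k$ have neighbours in $H$, and these two sets of neighbours are at distance at least $d$. While an ear exists, take a shortest one $R$; it is induced. Let $H'=G[V(H)\cup V(R)]$, and obtain $Y'$ from $Y$ by adding all vertices within distance $d+1$ of $r_1$ or $r_k$ in $H'$. Then (a) holds for $H'$ and $Y'$.

For (b), let $v\notin N[Y']\cup V(H')$ have a neighbour on $R$, and let $r_i$ and $r_j$ be its first and last such neighbours. Then $1<i\le j<k-1$. If $v$ has neighbours in $H$, they lie outside $Y'$, so $r_1\ldots r_iv$ is a shorter ear. If it has none and $j-i\ge3$, then $r_1\ldots r_ivr_j\ldots r_k$ is a shorter ear. Thus (b) holds, and we continue with $H'$ and $Y'$. By (a) and (b), an end of an ear has at most five neighbours in $H$, all of degree two. So the maximum degree of $H$ never exceeds six.

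\emph{Counting ears.} For each end of each ear, choose one of its neighbours in the graph $H$ to which the ear was added, and call it the \emph{anchor} of that end. Let $H^-$ consist of the first hole, the ears, and the edges from the ends to their anchors. In $H^-$ the anchors have degree three and all other vertices have degree two. No two anchors are adjacent, by (a) and the definition of an ear.

Two disjoint cycles of $H^-$ are anticomplete in $G$. An edge of $H^-$ between them would join two anchors. Any other edge of $H$ joins an end $r$ of an ear to a vertex $a'$ that is connected to the anchor $a$ of $r$ by a path of length at most two in $H^-$. The vertex $r$ and the vertices of this path other than $a$ are not anchors just after the ear is added, and they belong to $Y$ from then on. Hence every cycle of $H^-$ through $r$ or $a'$ contains $a$.

The vertex set of every cycle $C$ of $H^-$ contains a long hole. This is clear for the first hole. Otherwise let $R$ be the last ear that $C$ meets, and let $H_0$ be the graph to which $R$ was added. Then $C$ consists of $R$ and a path $c_0c_1\ldots$ of $H_0$ between its two anchors. In $H_0$, all vertices within distance $d$ of $c_0$ have degree two, and the other anchor is at distance at least $d$. So $c_j$ is at distance $j$ from $c_0$ for $j\le d$. It follows that $c_3,\ldots,c_{t+2}$ have no neighbour on $R$, and Observation~\ref{obs} applies to $G[V(C)]$.

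Therefore $H^-$ does not have $s$ disjoint cycles. The number of ears is $|E(H^-)|-|V(H^-)|$, and deleting a vertex lowers this difference by at most two. By Theorem~\ref{thm:ep} there are at most $2e(s)$ ears. The process ends with $|Y|=O(1)$ and no ear.

\emph{Meeting the holes.} For a connected set $K$ that avoids $N[Y]$ and touches $H$, let $\pi(K)=N[K]\cap V(H)$. We claim that one can move between any two vertices of $\pi(K)$, staying in $\pi(K)$, by steps of distance at most $d$. Each non-empty set $\pi(\{u\})$ with $u\in K$ has diameter at most two. Suppose that $u,v\in K\cap N[V(H)]$ are joined by a path in $K$ with no inner vertex in $N[V(H)]$. If one of them lies in $H$, then they are adjacent and $\pi(\{u\})$ meets $\pi(\{v\})$. Otherwise these two sets are at distance less than $d$, since the path is not an ear. The claim follows.

Let $\widehat K$ be the set of vertices of $H$ within distance $d$ of $\pi(K)$. By the claim, $\widehat K$ is connected. If two such sets $K_1,K_2$ touch, the claim applied to their union shows that $\widehat K_1$ meets $\widehat K_2$.

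Consider the long holes $C$ that avoid $N[Y]$ and touch $H$. The sets $\widehat C$ that miss $Y$ are subpaths of $H-Y$, which is a disjoint union of paths, and no $s$ of them are pairwise disjoint. So at most $s-1$ vertices meet them all. Let $Z$ be the set of vertices of $H$ within distance $d$ of these vertices or of $Y$. Then $|Z|=O(1)$, and $N[Z]$ meets every long hole that touches $H$. The other long holes lie in $G-N[V(H)]\in\G(s-1,t)$, to which we apply induction.
\end{proof}

\begin{lemma}\label{lem:sep}
Every $G\in\G(s,t)$ with non-negative vertex weights has a set $X$ of $O(1)$ vertices such that each component of $G-N[X]$ has at most half of the total weight.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hit} we may assume that $G$ has no long hole. Call a set \emph{heavy} if it has more than half of the weight. Let $P=p_1\ldots p_k$ be a shortest path as in Theorem~\ref{thm:gy}. We may assume $k>t$, and we let $X$ consist of its last $t$ vertices. The graph $G-N[\{p_1,\ldots,p_{k-1}\}]$ has a heavy component $B$, and $p_k$ has a neighbour in $B$.

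Suppose that $G-N[X]$ has a heavy component $D$. Then $D$ meets $B$, and $D\not\subseteq B$ by the choice of $P$. So some $u\in D\setminus B$ has a neighbour in $B$. The vertex $u$ is not on $P$ but has a neighbour on it, and its last neighbour $p_i$ satisfies $i\le k-t$. The path $up_i\ldots p_k$ and a shortest path from $p_k$ to $u$ through $B$ form a long hole, a contradiction.
\end{proof}

Fix a constant $f\ge 2t+1$ that bounds $|X|$ in both lemmas. Either set can be found in polynomial time by trying all candidates. (To detect a long hole, try to close each induced path on $t-1$ vertices outside the neighbourhood of its inner vertices.)

We treat our two problems together. From now on $G\in\G(s,t)$ has $n\ge2$ vertices.

\begin{definition}
An \emph{instance} consists of a set $U\subseteq V(G)$, a list $l(v)$ for each $v\in U$, a gain for each pair $(v,c)$ with $c\in l(v)$, and an additive constant. Either all lists are subsets of $\{0,1\}$, or all are subsets of $\{1,2,3\}$. A \emph{solution} gives each vertex of $U$ a colour from its list so that adjacent vertices never receive the same non-zero colour. The \emph{value} of the instance is the constant plus the largest total gain of a solution, or $-\infty$ if there is none.
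\end{definition}

The first kind of instance expresses MWSS, and the second weighted list 3-colouring. To \emph{assign} $c$ to $v$ is to add the gain of $(v,c)$ to the constant, delete $v$ from $U$ and, if $c\ne0$, delete $c$ from the lists of its neighbours. We always assign the colour of a one-element list, and discard an instance with an empty list. Consequently
\begin{equation}\label{eq:dep}
\text{the lists of any two vertices of $U$ have a common non-zero colour.}
\end{equation}

\begin{definition}
We \emph{obtain a property at cost $c$} if, in time $n^{O(c)}$, we replace an instance by $n^{O(c)}$ instances on subsets of $U$, each with the property, whose largest value is the value of the original instance.
\end{definition}

For example, we obtain $v\notin U$ at cost $1$ by assigning to $v$ each colour of its list in turn. When replacements are made one after another, their costs add. The letter $U$ always refers to the current instance. The graph $G$ never changes, so deleted vertices can still be used to exhibit holes. We count arithmetic operations on gains as single steps.

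\section{The Algorithm}\label{sec:algo}

Put $L=\lfloor\log_2n\rfloor+1$ and $\lambda=L+2$. The algorithm has three steps, which are detailed in the subsections below.

\medskip
\noindent\underline{\textsf{Algorithm}}
\begin{enumerate}
\item Colour and delete small sets $X_1,\ldots,X_m$, where $m=O(\log^2n)$, such that each $N[X_i]$ meets every remaining long hole, and no remaining vertex is close to more than $\lambda$ of the sets.
\item Remove the dependencies between their neighbourhoods: for each $i$, destroy every connected set that avoids $N[X_i]$ and meets most of the other neighbourhoods. No long hole survives this step.
\item Split the remaining graph into components of at most half its size, and repeat this step on each component.
\end{enumerate}

\subsection{Branching on a Dominating Vertex}

Let $\F_1,\ldots,\F_k$, $k\le n^2$, be families of non-empty vertex sets of size at most $f$. Give them non-negative weights $\mu_1,\ldots,\mu_k$ with sum at most one. A set $X$ \emph{covers} $\F_i$ if some member of $\F_i$ is contained in $U$ and every such member meets $N[X]$.

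\begin{lemma}\label{lem:branch}
Let $0<\delta\le1$. At cost $\delta^{-1}\log n$ we obtain that no set $X\subseteq U$ with $|X|\le f$ covers families of total weight at least $\delta$.
\end{lemma}

\begin{proof}
Define
\[
\varphi_i=\sum_{F\in\F_i,\;F\subseteq U}\ \sum_{u\in F}|l(u)|,\qquad \Psi=\sum_i\mu_i\ln(1+\varphi_i).
\]
Then $0\le\Psi=O(\log n)$, and $\Psi$ does not grow when $U$ or a list shrinks.

Suppose that a set $X$ as in the statement exists. For $x\in X$ and $c\in l(x)$, let $\Delta_i(x,c)$ be the decrease in $\varphi_i$ caused by assigning $c$ to $x$. If $F\subseteq U$ meets $N[X]$, then by (\ref{eq:dep}) one of these assignments deletes a vertex of $F$ or shortens a list in $F$. Hence $\sum_{x,c}\Delta_i(x,c)\ge\varphi_i/(3f)$ for each covered family. For such a family, a decrease by $\Delta$ lowers $\ln(1+\varphi_i)$ by at least $\Delta/(2\varphi_i)$. There are at most $3f$ pairs $(x,c)$, so one of them lowers $\Psi$ by at least $\delta/(18f^2)$.

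We create two instances, one by assigning $c$ to $x$ and one by deleting $c$ from $l(x)$, and repeat on both. A branch has at most $3n$ steps, of which $O(\delta^{-1}\log n)$ are of the first kind. This gives the stated cost.
\end{proof}

\begin{corollary}\label{cor:touch}
If the members of $\F$ have size at most $f$ and touch pairwise, then at cost $\log n$ we obtain that none of them is contained in $U$.
\end{corollary}

\begin{proof}
Any member contained in $U$ covers $\F$. Apply Lemma~\ref{lem:branch} with $\delta=1$.
\end{proof}

\begin{corollary}\label{cor:ball}
Let $w$ be a positive weight function on a non-empty set $A$, and let $0<\varepsilon\le1$. At cost $\varepsilon^{-2}\log n$ we obtain that every ball of radius $t$ in $G[A\cap U]$ has weight at most $\varepsilon w(A)$.
\end{corollary}

\begin{proof}
For $(a,b)\in A\times A$, let $\F_{ab}$ consist of the vertex sets of the $a$--$b$ paths in $G[A]$ with at most $2t+1$ vertices. Give it weight $w(a)w(b)/w(A)^2$, and apply Lemma~\ref{lem:branch} with $\delta=\varepsilon^2/2$.

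Suppose that a ball $B$ of weight more than $\varepsilon w(A)$ remains. Take $X$ from Lemma~\ref{lem:sep} for $G[A\cap U]$, with weight $w$ on $B$ and zero elsewhere. Then $X$ covers $\F_{ab}$ whenever $a,b\in B$ do not lie in a common component of $G[A\cap U]-N[X]$. These families have total weight at least $w(B)^2/(2w(A)^2)>\delta$, a contradiction.
\end{proof}

\subsection{Choosing the Dominating Sets}

\begin{definition}
Sets $X_1,\ldots,X_m$ of size at most $f$ form a \emph{spread system on $A$} if they are pairwise anticomplete and disjoint from $A$, and every $v\in A$ is close to at most $\lambda$ indices. Here $v$ is \emph{close} to $i$ if its distance from $X_i$ in $G[A\cup X_i]$ is at most $t$.
\end{definition}

\begin{lemma}\label{lem:spread}
Let $\emptyset\ne A\subseteq U$. Suppose that for each $B\subseteq A$ we can compute in polynomial time a set $X(B)\subseteq B$ of size at most $f$. At cost $m^3\log^4n$ we obtain a spread system $X_1,\ldots,X_m$ on $A\cap U$ in which each $X_i$ equals $X(B_i)$ for some $B_i$ with $A\cap U\subseteq B_i\subseteq A$.
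\end{lemma}

\begin{proof}
Let $M=m(f\lambda+1)$ and $\varepsilon=1/(fM)$. Start with $w(v)=1$ for all $v\in A$, and perform the following procedure for $i=1,\ldots,M$.

\medskip
\noindent\underline{\textsf{Procedure NextSet}}
\begin{enumerate}
\item Apply Corollary~\ref{cor:ball}. Put $B_i=A\cap U$ and $X_i=X(B_i)$.
\item Double the weight of each vertex within distance $t$ of $X_i$ in $G[B_i]$.
\item Assign colours to the vertices of $X_i$ in all possible ways.
\end{enumerate}

The total cost is $O(M^3\log n)=O(m^3\log^4n)$. Each round multiplies $w(A)$ by at most $1+1/M$, so $w(A)<3n<2^\lambda$ at the end. Thus no weight is doubled more than $\lambda$ times. A surviving vertex that is close to $i$ had its weight doubled in round $i$, which gives the bound on closeness.

The sets $X_i$ are disjoint. If $i<j$ and $x\in X_j$ has a neighbour in $X_i$, then the weight of $x$ was doubled in round $i$. So $X_j$ touches at most $f\lambda$ earlier sets. A greedy colouring splits the $M$ sets into $f\lambda+1$ groups of pairwise anticomplete sets, and we keep $m$ sets from a largest group.
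\end{proof}

\begin{definition}
Let $X_1,\ldots,X_m$ be a spread system on $A$. A subset of $A$ \emph{sees} the index $i$ if it meets $N[X_i]$. A \emph{link} between two distinct indices $i$ and $j$ is an induced path $xv_1\ldots v_ky$ of $G$ with $x\in X_i$, $y\in X_j$, $v_1,\ldots,v_k\in A$ and $k>t$. Its \emph{interior} is $\{v_1,\ldots,v_k\}$.
\end{definition}

Links are the dependencies that we shall work with. Note that a single vertex sees at most $\lambda$ indices.

\begin{lemma}\label{lem:link}
Let $J$ be a set of $\lambda+1$ indices. A connected set $T\subseteq A$ that sees all of them contains the interior of a link between two of them.
\end{lemma}

\begin{proof}
We may take $T$ minimal. Choose $v\in T$ such that $T\setminus\{v\}$ is connected. By minimality, some $i\in J$ is seen by $v$ and by no other vertex of $T$. There is also $j\in J$ to which $v$ is not close. Let $v_1\ldots v_k$ be a shortest path in $G[T]$ from $v_1=v$ to a vertex that sees $j$. Then $k>t$. Adding a neighbour of $v_1$ in $X_i$ and a neighbour of $v_k$ in $X_j$ gives a link.
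\end{proof}

\subsection{Removing the Dependencies: Sets Without Long Holes}

Where there is no long hole, two dependencies between the same dominating vertices must touch near their start.

\begin{lemma}\label{lem:start}
Let $xu_1\ldots u_ay$ and $xv_1\ldots v_by$, where $a,b>t$, be induced paths in a graph with no long hole. Then $\{u_1,\ldots,u_t\}$ and $\{v_1,\ldots,v_t\}$ touch.
\end{lemma}

\begin{proof}
Let $W=\{u_1,\ldots,u_t\}$. If no $v_j$ belongs to $N[W]$, then Observation~\ref{obs} applies to $W$ in the graph induced by the two paths. So let $j$ be least with $v_j\in N[W]$, and suppose that $j>t$. Then $v_j\notin W$, because $v_{j-1}\notin N[W]$. If $u_i$ is the first neighbour of $v_j$ in $W$, then $xu_1\ldots u_iv_j\ldots v_1x$ is a long hole, a contradiction.
\end{proof}

\begin{lemma}\label{lem:halve}
Let $A\subseteq U$, and suppose that $G[A]$ has no long hole. At cost $\log^7n$ we obtain that every component of $G[A\cap U]$ has at most $|A|/2$ vertices.
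\end{lemma}

\begin{proof}
We may assume $A\ne\emptyset$. Apply Lemma~\ref{lem:spread} with $m=\lambda+1$, taking $X(B)$ from Lemma~\ref{lem:sep} for $G[B]$ with unit weights. This costs $\log^7n$.

For vertices $x$ and $y$ in different sets of the system, let $\F_{xy}$ consist of the sets $\{v_1,\ldots,v_t\}$ over all links $xv_1\ldots v_ky$. To compute it, try each induced path $xv_1\ldots v_{t+1}$ and search for a continuation to $y$ outside $N[\{x,v_1,\ldots,v_t\}]$. All links lie in $G[A]$, so the members of $\F_{xy}$ touch pairwise by Lemma~\ref{lem:start}. We apply Corollary~\ref{cor:touch} to each of these $O(\log^2n)$ families. Now $U$ contains the interior of no link.

A component of $G[A\cap U]$ with more than $|A|/2$ vertices would see all $\lambda+1$ indices, by the choice of the sets $X_i$. This contradicts Lemma~\ref{lem:link}.
\end{proof}

\subsection{Removing the Dependencies: The General Case}

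Set
\[
g=s(12\lambda+1),\qquad p=2gL+\lambda+1,\qquad m=p+\lambda,\qquad \ell=L\,\bigl(2g+(fm)^2\bigr).
\]
Thus $m=O(\log^2n)$ and $\ell=O(\log^5n)$. Given a spread system $X_1,\ldots,X_m$ on $A$, call a subset of $A$ \emph{wide} if it is connected and sees at least $p$ indices. The next lemma is the heart of the algorithm.

\begin{lemma}\label{lem:wide}
Every family of pairwise anticomplete wide sets has at most $\ell$ members.
\end{lemma}

\begin{proof}
Suppose that $\T_0$ is a larger such family, and let $J_0=\{1,\ldots,m\}$. We construct $\T_0\supseteq\dots\supseteq\T_L$ and $J_0\supseteq\dots\supseteq J_L$, losing at most $2g+(fm)^2$ members and at most $2g$ indices in each round, so that the following holds.
\begin{quote}
$(*_h)$\quad If a connected subset of a member of $\T_h$ sees more than $\lambda$ indices of $J_h$, then it has at least $2^h$ vertices.
\end{quote}
This suffices. The family $\T_L$ has a member, this member sees at least $p-2gL>\lambda$ indices of $J_L$, and so it has at least $2^L>n$ vertices, which is absurd.

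Statement $(*_0)$ is trivial. Assume $(*_h)$. Call a link \emph{light} if it joins two indices of $J_h$, and its interior lies in a member of $\T_h$ and sees at most $3\lambda$ indices of $J_h$. Two light links with the same end vertices, whose interiors lie in different members, form a long hole. Such a hole \emph{uses} two indices and two members. Take a maximal collection of such holes in which no index and no member is used twice.

Draw an arc from a hole $C$ of the collection to another hole $D$ if the interior of one of the two links of $C$ sees an index used by $D$. Every out-degree is at most $6\lambda$, so the underlying graph is $(12\lambda+1)$-colourable. Two holes with no arc between them are anticomplete. As $G\in\G(s,t)$, the collection has at most $g$ holes.

Obtain $J_{h+1}$ by deleting the used indices, and discard the used members. By maximality, for each pair of vertices $x,y\in\bigcup_{i\in J_{h+1}}X_i$, at most one remaining member contains the interior of a light link with ends $x$ and $y$. Discard these at most $(fm)^2$ members too, and let $\T_{h+1}$ be what is left.

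Let $T$ be a connected subset of a member of $\T_{h+1}$ that sees more than $\lambda$ indices of $J_{h+1}$. By Lemma~\ref{lem:link}, it contains the interior $Q$ of a link between two of them. This link is not light, so $Q$ sees at least $3\lambda+1$ indices of $J_h$. The shortest initial subpath of $Q$ that sees more than $\lambda$ indices of $J_h$ sees at most $2\lambda$ of them. So the rest of $Q$ also sees more than $\lambda$. By $(*_h)$ both parts have at least $2^h$ vertices, which proves $(*_{h+1})$.
\end{proof}

\begin{lemma}\label{lem:holes}
At cost $\log^{15}n$ we obtain that $G[U]$ has no long hole.
\end{lemma}

\begin{proof}
We may assume $U\ne\emptyset$. Apply Lemma~\ref{lem:spread} to the whole of $U$, taking $X(B)$ from Lemma~\ref{lem:hit} for $G[B]$. This costs $\log^{10}n$. Let $A$ be the set of remaining vertices, and let $A_i=A\setminus N[X_i]$. No graph $G[A_i]$ has a long hole. For each $i=1,\ldots,m$, perform the following procedure $L$ times.

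\medskip
\noindent\underline{\textsf{Procedure HalveWideComponents}}
\begin{itemize}
\item[] List the wide components of $G[A_i\cap U]$. For each listed component $K$ in turn, apply Lemma~\ref{lem:halve} to $K\cap U$.
\end{itemize}

By Lemma~\ref{lem:wide} at most $\ell$ components are listed, so the total cost is $mL\ell\log^7n=O(\log^{15}n)$. A component that is wide after the procedure lies in a listed component, and has at most half its size. After $L$ repetitions, $A_i\cap U$ therefore contains no wide set.

Suppose that a long hole $C$ remains. It lies in no $A_i$, so it sees all $m$ indices. Walk along $C$ and stop as soon as at least $p$ indices have been seen. The path traversed is wide and sees at most $p-1+\lambda<m$ indices. So it lies in some $A_i\cap U$, a contradiction.
\end{proof}

{\bf Analysis.} Lemma~\ref{lem:holes} carries out Steps 1 and 2. For Step 3 we apply Lemma~\ref{lem:halve} with $A=U$, and solve the components of each resulting instance separately. The time $T(k)$ for an instance on at most $k$ vertices with no long hole satisfies
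\[
T(k)\le n^{O(\log^7n)}\,T(\lfloor k/2\rfloor),
\]
so $T(n)=n^{O(\log^8n)}$. Recording the assignments along a best branch gives an optimal solution.

\begin{theorem}\label{thm:upper}
For all fixed $s$ and $t$, MWSS and weighted list 3-colouring can be solved in time $n^{O(\log^{15}n)}$ for $n$-vertex graphs in $\G(s,t)$.
\end{theorem}

\section{The Lower Bound}\label{sec:lower}

In this section $t=5$. Let $F$ be a graph whose vertices are partitioned into stable sets $V_1,\ldots,V_k$. Deciding whether $F$ has a clique of size $k$ is W[1]-hard with parameter $k$ \cite{book}. We encode this question in a graph $G\in\G(2,5)$. The labels below are arranged as in the graphs of Bonamy et al.\ \cite{Bonamy} that have large treewidth and no two anticomplete cycles.

For $1\le q<2^k$, let the \emph{label} $h(q)\in\{1,\ldots,k\}$ be the largest $j$ such that $2^{j-1}$ divides $q$. Then
\begin{equation}\label{eq:ruler}
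\text{between any two numbers with labels greater than $j$ lies a number with label $j$.}
\end{equation}
For each \emph{row} $a\in\{1,\ldots,k\}$ and each $q$, the graph $G$ has a \emph{block} $K(a,q)$ with label $h(q)$. The block has one vertex for every pair $(c,x)\in V_a\times V_{h(q)}$ such that $c=x$ or $cx\in E(F)$. We call $c$ the \emph{carry} of the vertex and $x$ its \emph{choice}. There are three types of edges:
\begin{enumerate}
\item[(1)] any two vertices of a block are adjacent;
\item[(2)] vertices of $K(a,q)$ and $K(a,q+1)$ are adjacent if their carries differ;
\item[(3)] vertices of different blocks with the same label are adjacent if their choices differ.
\end{enumerate}
A vertex has the label of its block, and an edge of type 3 has the label of its ends. The graph $G$ has at most $k2^k|V(F)|^2$ vertices.

\begin{lemma}\label{lem:correct}
$G$ has a stable set of size $k(2^k-1)$ if and only if $F$ has a clique of size $k$.
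\end{lemma}

\begin{proof}
Such a stable set has one vertex in each block. Its vertices in row $a$ have a common carry $c_a$, and its vertices with label $j$ have a common choice $x_j$. Every label occurs in every row. Hence $c_a=x_a$, as $V_a$ is stable, and $x_ax_j\in E(F)$ for $a\ne j$. Conversely, given a clique $x_1,\ldots,x_k$ with $x_j\in V_j$, take the vertex $(x_a,x_{h(q)})$ from each block $K(a,q)$.
\end{proof}

\begin{lemma}\label{lem:class}
Any two long holes of $G$ touch.
\end{lemma}

\begin{proof}
Let $C$ be a long hole. A block contains at most two vertices of $C$, and these are consecutive, so deleting a block leaves $C$ connected. If $C$ had no edge of type 3, it would therefore lie in two consecutive blocks of one row and have at most four vertices. So we may define $j(C)$ as the least label of an edge of type 3 on $C$.

We claim that $C$ has a vertex with each label $i\le j(C)$. Suppose that it has none with label $i$; then $i<j(C)$. Deleting the blocks with label $i$ cuts the rows into segments. By (\ref{eq:ruler}), each segment has at most one block with label greater than $i$.

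Let $K$ be a block that contains an end of an edge of type 3 on $C$, and let $S$ be its segment. The other end of that edge lies outside $S$. Every edge of $C$ that leaves $S$ has type 3, and so has an end in $K$. Since $C-K$ is connected, it avoids $S$. Thus no edge of type 2 on $C$ has an end in $K$. Following $C$ from block to block, we find that all its vertices have the same label. Two non-adjacent vertices with the same label have the same choice. The complement of a cycle of length at least five is connected, so all vertices of $C$ have the same choice. This is impossible, as $C$ has an edge of type 3, and the claim is proved.

Now let $C$ and $D$ be long holes with $j(D)\le j(C)$. Then $D$ has an edge $uv$ of type 3 with label $j(D)$, and $C$ has a vertex $z$ with that label. The choice of $z$ differs from that of $u$ or of $v$, so $z$ is adjacent to one of them.
\end{proof}

\begin{theorem}\label{thm:lower}
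A maximum stable set of an $n$-vertex graph in $\G(2,5)$ cannot be found in polynomial time unless {\rm FPT${}={}$W[1]}, and cannot be found in time $n^{o(\log n)}$ unless ETH fails.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:correct} and~\ref{lem:class}, a polynomial time algorithm would decide whether $F$ has a clique of size $k$ in time $2^{O(k)}|V(F)|^{O(1)}$.

Under ETH, the 3-colourability of an $N$-vertex graph cannot be decided in time $2^{o(N)}$ \cite{IPZ}. Given such a graph, split its vertices into $k=\lceil\sqrt N\rceil$ parts of size at most $k$. Let $V_j$ be the set of proper 3-colourings of the $j$th part, and join two colourings of different parts in $F$ if their union is proper. The cliques of size $k$ in $F$ correspond to the 3-colourings of the graph. Here $G$ has $n=2^{O(\sqrt N)}$ vertices, so $n^{o(\log n)}=2^{o(N)}$.
\end{proof}

The class $\G(2,5)$ is contained in $\G(s,t)$ for $s\ge2$ and $t\ge5$, and ETH rules out quasi-polynomial algorithms for NP-hard problems. Theorems~\ref{thm:upper} and~\ref{thm:lower} therefore give the following.

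\begin{corollary}
Assume ETH. For all $s\ge2$ and $t\ge5$, MWSS in graphs with no $sC_t$ induced minor is neither solvable in polynomial time nor NP-hard.
\end{corollary}

\section{Summary}\label{sec:summary}

Every graph of maximum degree two is an induced minor of some $sC_t$. Excluding such a graph as an induced minor thus makes MWSS solvable in quasi-polynomial time. If the excluded graph has two cycles of length at least five, this cannot be improved to polynomial time unless FPT${}={}$W[1]. We leave the following questions open.
\begin{itemize}
\item Can MWSS be solved in time $n^{O(\log n)}$ in $\G(s,t)$? This would match Theorem~\ref{thm:lower}. We have not tried to lower the exponent $15$.
\item Is MWSS polynomial in $\G(s,4)$? The graphs of Section~\ref{sec:lower} can have many anticomplete 4-cycles.
\item Does list 3-colouring also require superpolynomial time in some class $\G(s,t)$?
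\end{itemize}

\end{document}
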